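\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[bookmarks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{conjecture}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{rem}{Remark}

\newcommand{\Mm}{\mathcal M}
\newcommand{\Xx}{\mathcal X}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\acl}{\operatorname{acl}}
\newcommand{\loc}{\operatorname{loc}}
\newcommand{\Cb}{\operatorname{Cb}}
\newcommand{\tp}{\operatorname{tp}}

\begin{document}

\begin{center}
{\LARGE\bf Zilber's trichotomy for limits of\\[0.5ex] constructible structures}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
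\end{center}

\begin{abstract}
We show that a strongly minimal structure is locally modular or interprets a pure algebraically closed field, provided that each sentence true in it has a model definable in some algebraically closed field. In particular, the trichotomy holds for strongly minimal structures interpretable in existentially closed difference fields of any characteristic.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}

Ax \cite{ax} proved that an injective polynomial self-map of $\mathbb C^n$ is surjective by observing that a counterexample, being described by a single first-order sentence, would already exist over a finite field. The pattern is now familiar: a structure may be very regular merely because each sentence true in it has a model of a restricted kind. The regularity that concerns us is the one predicted by Zilber's trichotomy \cite{zil84}. It says that a strongly minimal structure either interprets an algebraically closed field or is locally modular, and thus combinatorial or linear in nature.

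Hrushovski \cite{hr93} showed that this is false in general. It is true for Zariski geometries \cite{hz}, and it is true for two classes of structures that come with no distinguished closed sets. The first is the class of pseudofinite structures. A pseudofinite strongly minimal set is unimodular, and hence locally modular (\cite{hr92}, see \cite{pil14}). The second is the class of \emph{constructible} structures, those definable in an algebraically closed field, for which the statement is known as the restricted trichotomy. Following work of Marker and Pillay \cite{mp}, it was obtained by Rabinovich \cite{rab} when the universe is the affine line and by Hasson and Sustretov \cite{hs} when it is any curve. Castle \cite{castle} treated universes of all dimensions in characteristic $0$. The general case is due to Castle, Hasson and Ye \cite{chy}, whose theorem also covers structures definable in algebraically closed valued fields.

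The first of these classes is closed under ultraproducts and the second is not. Call a structure \emph{pseudo-constructible} if each sentence true in it has a constructible model. No condition is placed on the characteristic of the field, or on the dimension and the degrees of the sets involved. This is the smallest elementary class containing the two above, and Zilber's conjecture restricted to it reads as follows.\footnote{The terms are explained in Section~\ref{background}. We have not seen this case of the conjecture singled out in print.}

\begin{conjecture}\label{conj}
Let $\Mm$ be a pseudo-constructible strongly minimal structure that is not locally modular. Then $\Mm$ interprets an algebraically closed field $F$, in definable finite-to-finite correspondence with the universe, and every $\Mm$-definable subset of $F^n$ is definable in the field $F$.
\end{conjecture}

We prove Conjecture~\ref{conj} in Theorem~\ref{main}. By Hrushovski's theorem on the Frobenius \cite{hrfrob}, it applies to every strongly minimal structure interpretable in a model of ACFA, the theory of existentially closed difference fields, positive characteristic included (Corollary~\ref{acfa}). This should not be confused with the trichotomy of \cite{ch,chp}, which concerns minimal types with \emph{all} the structure induced on them by the difference field.

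The conjecture does not follow from the restricted trichotomy by compactness. A constructible model of a finite part of the theory of $\Mm$ need not be strongly minimal. Moreover, the known proofs involve orders of contact and degrees of inseparability, which need not stay bounded along a sequence of such models. There are indeed non locally modular limits that are not constructible (Example~\ref{cover}).

The proof has two steps. In the first (Section~\ref{spec}) we compare algebraic dependence in $\Mm$ with specialization in the sense of algebraic geometry. The main result there is Proposition~\ref{circuit}, which is proved by counting the points in which a definable hypersurface meets a curve. It implies that the universe has dimension one (Proposition~\ref{dimone}).

In the second step (Section~\ref{field}) we choose a smooth projective curve $X$, possibly of nonstandard genus, and consider the subvarieties of its powers whose dimension is correctly computed by $\Mm$. We show that they are the irreducible closed sets of a Zariski geometry (Theorem~\ref{zariski}). The delicate point is that an intersection of two of them has only finitely many components, although its degree may be infinite. The theorem of Hrushovski and Zilber then supplies a field, which we carry back to $\Mm$. For constructible structures this gives a new proof of the restricted trichotomy by way of \cite{hz}, a route proposed by Zilber in \cite{zil14}.

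The first step owes much to earlier work. Recognizing a degenerate configuration by a drop in the number of intersection points is the method of \cite{rab,mp,hs}, where it is applied to tangency. Its application to frontier points goes back to Peterzil and Starchenko \cite{ps}. For constructible structures, Corollary~\ref{matroid} is a variant of the detection of closures of \cite{castle,chy}, and the plan of using such a statement to bound the dimension of the universe is Castle's. Our proofs need no Hausdorff topology, and they use a connectedness theorem where those papers use purity of the ramification locus. We make no use of slopes.

Finally, our argument does not recover the results of \cite{chy} on valued fields, because the second step is global. Nor does it apply to structures interpretable in separably closed fields, where definable bijections need not preserve dimension.

\section{Model-theoretic background}\label{background}

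This section fixes the terminology and gives two examples. General references are \cite{marker,pillay}. Model theorists need only look at Definition~\ref{pc} and Fact~\ref{family}. \emph{Definable} and \emph{interpretable} always allow parameters.

A structure is \emph{constructible} if, up to isomorphism, its universe and its basic relations are constructible sets over an algebraically closed field. By elimination of quantifiers and of imaginaries, this is the same as being interpretable in such a field. Finite structures are constructible.

\begin{defn}\label{pc}
A structure is \emph{pseudo-constructible} if every sentence true in it has a constructible model.
\end{defn}

The property is preserved under elementary equivalence, passing to reducts, naming parameters and interpretations. Indeed, a sentence about an interpreted structure translates into one about the ambient structure, in which the parameters are existentially quantified.

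An infinite structure is \emph{strongly minimal} if in each of its elementary extensions every definable subset of the universe is finite or cofinite. The model-theoretic algebraic closure $\acl$ is then a pregeometry. We write $\rk$ for the associated rank of tuples and of definable sets, which is Morley rank. Over a given set, all $n$-tuples of rank $n$ have the same type. We write $\Cb(v/w)$ for the canonical base of the strong type of $v$ over $w$, the analogue of a minimal field of definition. If $v_1,v_2,\dots$ is a Morley sequence in that strong type, then for large $l$ the canonical base is definable over $v_1,\dots,v_l$, and so
\begin{equation}\label{cb}
\rk \Cb(v/w)=\rk(v_1,\dots,v_l)-l\cdot\rk(v/w).
\end{equation}

The structure is \emph{not locally modular} if some pair $v$ and tuple $w$, in an elementary extension, satisfy $\rk(v/w)=1$ and $\rk\Cb(v/w)\ge2$. This condition is invariant under naming parameters and under finite-to-finite correspondences. We use it in the following standard form, in which $C$ is what \cite[\S2]{castle} calls an excellent family. For $C\subseteq M^2\times M^2$ put $C_t=\{z:(z,t)\in C\}$ and $C^z=\{t:(z,t)\in C\}$.

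\begin{fact}\label{family}
An $\aleph_1$-saturated strongly minimal structure with universe $M$ is not locally modular if and only if there is a definable $C\subseteq M^2\times M^2$ of rank $3$ such that
\begin{enumerate}[label=\textup{(C\arabic*)}]
\item for every $t$, both projections $C_t\to M$ have finite fibres;
\item for every $z$, the set $C^z$ has rank at most $1$;
\item for every $t$, there are only finitely many $u$ with $C_t\cap C_u$ infinite.
\end{enumerate}
\end{fact}

Since $C$ has rank $3$, the set $C^z$ has rank exactly $1$ whenever $z$ has rank $2$ over the parameters of $C$.

\begin{example}\label{frob}
A sentence follows from ACFA if and only if it holds in the difference field $(\overline{\mathbb F}_q,x\mapsto x^q)$ for all large prime powers $q$ (\cite{hrfrob}, see also \cite{sv}). So every sentence consistent with ACFA holds in one of these structures, and they are constructible. Thus all models of ACFA are pseudo-constructible.
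\end{example}

\begin{example}\label{cover}
The following structure is one of the non-algebraic covers of \cite[\S10]{hz}. It is not needed in the proof. Let $H$ be the group generated by $A$ and $B$, subject to the commutator $\varepsilon=[A,B]$ being central of order $2$. Let $E$ be a complex elliptic curve. The group $H_n=H/\langle A^{2n},B^{2n}\rangle$ is a central extension of $E[2n]$, the Galois group of the multiplication map $2n\colon E\to E$. The absolute Galois group of $\mathbb C(E)$ is projective, so over a dense open subset of $E$ this cover lifts to an $H_n$-torsor. Add a free $H_n$-orbit over each missing point. We get a constructible set with a free action of $H_n$, whose quotient by $\varepsilon$ is $E(\mathbb C)$. Equip it with $A$, $B$ and the preimages of all subvarieties of powers of $E$ defined over a fixed countable field of definition of $E$.

Let $\Mm$ be a non-principal ultraproduct of these structures. The group $H$ acts freely on $\Mm$, so a field automorphism fixing a large enough countable algebraically closed subfield lifts to $\Mm$, one orbit at a time. It follows that every definable subset of the universe is countable or cocountable. By saturation, $\Mm$ is strongly minimal. It interprets a field, and so is not locally modular.

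No model of its theory is constructible. Otherwise, by \cite[Theorem~4.15]{poizat}, $H$ would act faithfully and birationally on an algebraic double cover of an elliptic curve, lifting translations. Such a cover is split or of genus one, and in both cases $A$ and $B$ would commute.
\end{example}

\section{Specializations}\label{spec}

A definable set in a constructible structure need not be closed, and it may have components of small dimension. Both features interfere with counting intersections: when an intersection point is lost to the frontier, another may appear on a small component and hide the loss. After setting up the notation, we describe a family of curves for which such compensation is impossible. Only finitely many formulas enter the argument, so it is insensitive to degrees.

\subsection{Dimension and rank}\label{setting}

\textbf{Until Theorem~\ref{main} we fix a countable language, structures $\Mm_i$ in that language constructible over algebraically closed fields $k_i$ ($i\in\mathbb N$), and a non-principal ultrafilter on $\mathbb N$. We assume that the ultraproduct $\Mm_0$ of the $\Mm_i$ is strongly minimal and not locally modular.}

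Choose algebraically closed $K_i\supseteq k_i$ of infinite transcendence degree over $k_i$, and let $k\subseteq K$ be the ultraproducts of these fields. Let $\Mm$, with universe $M$, be the ultraproduct of the structures $\Mm_i(K_i)$. Then $\Mm_0\prec\Mm$, and both are $\aleph_1$-saturated. \emph{Types, ranks, independence and $\acl$ are always taken in $\Mm$, over $\Mm_0$.} We fix an $\Mm_0$-definable family $C$ as in Fact~\ref{family}.

An \emph{internal} variety or constructible set is a sequence of varieties or constructible sets over the $k_i$, taken modulo the ultrafilter. It is called irreducible, smooth, and so on, if almost all its terms are, and its dimension is a nonstandard natural number. We identify it with the ultraproduct of its sets of $K_i$-points, and we usually omit the word ``internal''. Theorems of algebraic geometry are applied to such objects term by term. Every $\Mm_0$-interpretable set is an internal constructible set. The word \emph{finite} keeps its standard meaning, so an internal set of dimension $0$ may be infinite.

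For finite tuples $a=(a_i)$ and $b=(b_i)$, let $\dim(a/b)$ be the nonstandard number given by the transcendence degrees of $k_i(a_i,b_i)$ over $k_i(b_i)$. It is additive in towers. Let $\loc(a)$ be the irreducible variety given by the loci of the $a_i$ over $k_i$. We call $a$ a \emph{generic} point of $\loc(a)$, and any point of $\loc(a)$ a \emph{specialization} of $a$. Tuples with the same locus have the same type. If $a$ lies in the closure of a constructible set $D$ and $\dim(a)\ge\dim D$, then $a\in D$.

Put $d=\dim M$. A pseudofinite strongly minimal structure is locally modular \cite[Corollary~1.2]{pil14}, so $d\ge1$. For the moment $d$ may be infinite.

\begin{lemma}\label{dimrk}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $D\ne\emptyset$ is interpretable in $\Mm$, then $\dim D=d\cdot\rk D$. In particular $\dim(a/b)\le d\cdot\rk(a/b)$.
\item If $\dim(a/b)=\dim(a)$, then $\rk(a/b)=\rk(a)$.
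\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $D\subseteq M^n$ have rank $r$. It is a finite union of sets that project to $M^r$ with bounded finite fibres, so $\dim D\le dr$. Some projection of $D$ to $M^r$ has a complement of rank less than $r$, hence of dimension less than $dr$, so equality holds. For a quotient by a definable equivalence relation, partition it according to the rank of the classes and subtract the dimension of a class.

(ii) For almost all $i$, the field-theoretic type of $a_i$ over $k_i(b_i)$ is finitely satisfiable in $k_i$. So $\tp(a/b)$ is finitely satisfiable in $\Mm_0$.
\end{proof}

As in \cite{castle}, a tuple $a$ is \emph{coherent} if $\dim(a)=d\cdot\rk(a)$. By additivity and part (i), subtuples of coherent tuples are coherent.

\begin{lemma}\label{twopoint}
Suppose that $z\in C_t$ and $\rk(t/A,z)=\rk(t/A)\ge1$. Then $z\in\acl(A)$.
\end{lemma}

\begin{proof}
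In an elementary extension, let $u$ realize $\tp(t/A,z)$ independently from $t$ over $A,z$. Then $(t,u)$ is independent from $z$ over $A$. As $u\notin\acl(t)$, condition (C3) gives $z\in\acl(t,u)$.
\end{proof}

Fix a smooth locally closed $M^\circ\subseteq M$ of pure dimension $d$, containing all points of $M$ of dimension $d$. If $(z,t)\in C$ has dimension $3d$, then $\dim(z)=\dim(t)=2d$ by (C1) and (C2). We may therefore also fix a smooth locally closed $C^\circ\subseteq C\cap(M^\circ)^4$ of pure dimension $3d$, containing all points of $C$ of dimension $3d$. Locally, $C^\circ$ is cut out in $(M^\circ)^4$ by $d$ equations.

\subsection{Intersection numbers and circuits}

We need the classical bound on the number of points in a fibre. In this statement the fields and varieties are ordinary ones, and points are counted without multiplicity.

\begin{fact}\label{count}
Let $k\subseteq K$ be algebraically closed fields and $\pi\colon W\to V$ a morphism of quasi-projective $k$-varieties. Assume that $V$ is smooth and irreducible, and that all irreducible components of $W$ have dimension at least $\dim V$. If the fibre over $v\in V(K)$ is finite and $u\in V(K)$ is generic over $k$, then $\#\pi^{-1}(v)\le\#\pi^{-1}(u)$.
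\end{fact}

\begin{proof}
Let $W'$ be a component meeting $\pi^{-1}(v)$. Near that fibre it is quasi-finite over $V$, so it has dimension $\dim V$ and dominates $V$. By Zariski's Main Theorem its quasi-finite locus is open in a variety $W''$ finite over $V$. Normalize $V$ in a finite normal extension of $k(V)$ containing $k(W')$. The automorphism group of the extension is transitive on each geometric fibre of the normalization, and the normalization maps onto $W''$. So the number of points of $W'$ over $v$ is at most the separable degree of $k(W')$ over $k(V)$. This is the number of points of $W'$ over $u$. These points are generic in $W'$, and so lie on no other component.
\end{proof}

An $n$-tuple is a \emph{circuit} if it has rank $n-1$ and any $n-1$ of its coordinates are independent.

\begin{prop}\label{circuit}
Let $a\in M^n$ be a coherent circuit, and let $b$ be a specialization of $a$ with $\dim(b_j)=d$ for all $j$. If $\rk(b)\ge n-1$, then $b$ is a circuit.
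\end{prop}

\begin{proof}
The case $n=1$ does not occur. If $n=2$, then $\dim(b)\ge\dim(a)$ and the two tuples have the same locus. So let $n\ge3$, and suppose that $b$ is not a circuit. We may assume that $b_1,\dots,b_{n-1}$ are independent.

Choose an $\Mm_0$-definable $S\subseteq M^n$ containing $a$, on which each projection omitting one coordinate has finite fibres. Then $\rk S=n-1$, and every point of $S$ of rank $n-1$ is a circuit. Hence $b\notin S$. Let $S'$ be the union of the components of dimension $(n-1)d$ of the closure of $S$. By coherence $\loc(a)$ is one of them, so $b\in S'$.

For $u=(u_1,\dots,u_n)\in(M^2)^n$ put
\[
\Sigma_u=\{(y,x)\in M\times S:\ (y,x_j)\in C_{u_j}\text{ for all }j\}.
\]
By (C2) the total space of this family has rank at most $1+(n-1)+n=2n$. So $\Sigma_u$ has the same finite cardinality $\nu$ for all $u$ of rank $2n$.

Choose $c\in M$ with $\dim(c/b)=d$, and put $z_j=(c,b_j)$. Then choose $t=(t_1,\dots,t_n)$ in $\prod_jC^{z_j}$ with $\dim(t/b,c)=nd$. The $t_j$ are independent and of rank $1$ over $b,c$, and each $(z_j,t_j)$ has dimension $3d$.

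\medskip\noindent\textbf{Claim 1.} $\rk(t_j/c)=2$ for all $j$, and $\rk(t)=2n$.

We have $\rk(b_j,t_j/c)=2$ and $b_j\in\acl(c,t_j)$, which gives the first assertion. In the same way $A=(t_1,\dots,t_{n-1})$ has rank $2n-2$ over $c$. Hence $c\notin\acl(A)$, and so $z_n\notin\acl(A)$. Since $\rk(t_n/A,z_n)=1$, Lemma~\ref{twopoint} gives $\rk(t_n/A)=2$. This proves the claim.

\medskip\noindent\textbf{Claim 2.} If $(y,x)\in\Sigma_t$, then $y\notin\acl(b,c)$.

Otherwise $x_j\in\acl(b,c,t_j)$ for all $j$. Since $x\in S$, the element $x_j$ is also algebraic over $b$, $c$ and the $t_l$ with $l\ne j$. By independence, $x_j\in\acl(b,c)$. So $t_j$ has rank $1$ over $z_j,y,x_j$, and Lemma~\ref{twopoint} with $A=z_j$ shows that $y,x_j\in\acl(c,b_j)$. In particular
\[
y\in\acl(c,b_1)\cap\acl(c,b_2)=\acl(c).
\]
If $x_j$ were in $\acl(c)$ as well, then (C2) would give $\rk(t_j/c)\le1$, against Claim~1. Thus $x_j$ and $b_j$ are interalgebraic over $c$, for every $j$. It follows that $\rk(x/c)\ge n-1$, so $x$ is a circuit over $c$, and so is $b$. But $c$ is independent from $b$, and $b$ is not a circuit. This proves the claim.

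\medskip\noindent\textbf{Claim 3.} Let $x\in S\cup S'$ and $y\notin\acl(b,c)$, and suppose that $w_j=(y,x_j)$ lies on $C_{t_j}$ for all $j$. Then $\dim(y,x/b,c,t)=0$, $\dim(x)=(n-1)d$, and $\dim(w_j,t_j)=3d$ for all $j$.

As $w_j\notin\acl(z_j)$, Lemma~\ref{twopoint} gives $t_j\in\acl(z_j,w_j)$. Therefore
\[
nd=\dim(t/b,c)\le\dim(t,y,x/b,c)=\dim(y,x/b,c)\le d+(n-1)d.
\]
Equality holds throughout, which gives the first two assertions. It also shows that $x\in S$ and that $\dim(w_j/b,c)=2d$. Hence $\dim(z_j,w_j)=4d$. Since $\dim(z_j/t_j)\le d$, the last assertion follows.

\medskip
Let $V$ be the component of $(M^\circ)^{2n}$ containing $t$, and let
\[
W=\{(y,x,u)\in M^\circ\times(S'\cap(M^\circ)^n)\times V:\ (y,x_j,u_j)\in C^\circ\text{ for all }j\}.
\]
It is locally cut out by $nd$ equations in a variety of pure dimension $3nd$. So its components have dimension at least $2nd=\dim V$.

Every point $(y,x)$ of the fibre of $W$ over $t$ has dimension $0$ over $b,c,t$. This follows from (C1) if $y\in\acl(b,c)$, and from Claim~3 otherwise. So the fibre has dimension $0$. By Claims~2 and~3 it contains $\Sigma_t$, which has $\nu$ elements by Claim~1. It also contains $(c,b)$, which is not in $\Sigma_t$. By Fact~\ref{count}, the fibre over a generic $u\in V$ has at least $\nu+1$ points. Each of these points $(y,x)$ satisfies
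\[
2nd=\dim(u)\le\dim(y,x)+\dim(u/y,x)\le d+\dim(x)+nd.
\]
Thus $\dim(x)\ge(n-1)d$, and $x\in S$. So $\Sigma_u$ has more than $\nu$ elements, although $\rk(u)=2n$. This is a contradiction.
\end{proof}

For a set $J$ of indices, let $a_J$ denote the corresponding subtuple of $a$.

\begin{cor}\label{matroid}
Let $a\in M^n$ be coherent, and let $b$ be a specialization of $a$ with $\dim(b_j)=d$ for all $j$. Then $\rk(b)\le\rk(a)$. If equality holds, then $\rk(b_J)=\rk(a_J)$ for all $J$.
\end{cor}

\begin{proof}
By the proposition, $b_J$ is dependent whenever $a_J$ is a circuit. So a set of indices independent for $b$ is independent for $a$, which gives the inequality.

Suppose that the ranks are equal, and let $I$ index a basis of $b$, hence also of $a$. Suppose that $I'=(I\setminus\{l\})\cup\{j\}$ indexes another basis of $a$. The unique $J\subseteq I\cup\{j\}$ for which $a_J$ is a circuit contains $l$ and $j$. As $\rk(b_J)\ge|J|-1$, the tuple $b_J$ is a circuit too, and so $I'$ indexes a basis of $b$. Every basis of $a$ is reached from $I$ by such exchanges. Thus $a$ and $b$ have the same bases, and hence the same rank function.
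\end{proof}

\subsection{The dimension of the universe}

We use Hartshorne's theorem \cite{hart62} that the spectrum of a Cohen--Macaulay local ring is connected in codimension one. This means that any two irreducible components are joined by a chain of components in which neighbours meet in codimension one.

\begin{prop}\label{dimone}
$d=1$.
\end{prop}

\begin{proof}
Consider the subscheme $W$ of $(M^\circ)^8$ consisting of the tuples $(z_1,z_2,t_1,t_2)$ with $(z_j,t_l)\in C^\circ$ for all $j,l\in\{1,2\}$. These tuples have rank at most $4$, since by (C3) either $t_2\in\acl(t_1)$ or $z_1,z_2\in\acl(t_1,t_2)$. Also, $W$ is locally cut out by $4d$ equations in a smooth variety of dimension $8d$. So it is a local complete intersection of pure dimension $4d$, and in particular it is Cohen--Macaulay.

For a component $Y$ of $W$ with generic point $(z_1,z_2,t_1,t_2)$, put $e(Y)=\dim(z_1,z_2)$. The closed subsets $W_1=\{z_1=z_2\}$ and $W_2=\{t_1=t_2\}$ of $W$ are each locally cut out by $2d$ equations in $(M^\circ)^6$. So they are unions of components of $W$. On the components of $W_1$ we have $e\le2d$. On those of $W_2$ we have $e\ge3d$, because $\dim(t_1/z_1)\le d$.

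Take $(z,t)\in C$ of dimension $3d$. The point $P=(z,z,t,t)$ lies in $W_1\cap W_2$. Apply Hartshorne's theorem, for each $i$, to the local ring of $W$ along $\loc(P)$. We obtain components $Y,Y'$ with $e(Y)\ne e(Y')$, and a point $b\in Y\cap Y'$ of dimension $4d-1$ which specializes to $P$. The coordinates of $P$ have dimension $d$, so those of $b$ do too.

If $d\ge2$, then $\dim(b)>3d$, and so $\rk(b)=4$. The generic points of $Y$ and $Y'$ are coherent of rank $4$. By Corollary~\ref{matroid}, the rank of $(z_1,z_2)$ at either of them equals its rank at $b$. By coherence $e(Y)=e(Y')$, a contradiction.
\end{proof}

\section{Interpretation of the field}\label{field}

We now know that $M$ is a curve, up to a set of dimension $0$. Both this set and the genus of the curve may be infinite. We get rid of the former by passing to a smooth projective model, and we choose that model so that the latter does no harm. First we recall the two theorems that produce the field.

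\subsection{Zariski geometries and the field configuration}

\begin{defn}[\cite{hz}]
A \emph{Zariski geometry} on an infinite set $D$ is a family of Noetherian topologies on the sets $D^n$ with the following properties.
\begin{enumerate}[label=\textup{(Z\arabic*)},start=0]
\item The diagonals $x_j=x_l$ are closed. A map $D^n\to D^m$ is continuous if each of its coordinates is a constant or a projection.
\item A projection of an irreducible closed set contains a non-empty open subset of its closure.
\item $D$ is irreducible. If $Z\subseteq D^n\times D$ is closed, its fibres over $D^n$ other than $D$ are finite of bounded size.
\item $\dim D^n\le n$. If $Z\subseteq D^n$ is closed and irreducible, every component of its intersection with a diagonal has dimension at least $\dim Z-1$.
\end{enumerate}
Here dimension means Krull dimension.
\end{defn}

\begin{fact}[{\cite[\S2 and Theorem~B]{hz}, see also \cite[\S8.3]{marker}}]\label{hzfact}
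A Zariski geometry, with its closed sets as basic relations, is strongly minimal and eliminates quantifiers. The Morley rank of a closed set is its dimension. If the geometry is not locally modular, it interprets an algebraically closed field of rank $1$.
\end{fact}

A \emph{field configuration} over a model of a strongly minimal theory is a sextuple $(a,b,c,x,y,z)$ of tuples such that, over that model,
\begin{itemize}
\item $a,b,c$ have rank $2$, $x,y,z$ have rank $1$, and any two of the six are independent;
\item $\rk(a,b,c)=4$, $\rk(a,x,y)=\rk(b,y,z)=\rk(c,x,z)=3$, and every other triple is independent;
\item $\Cb(x,y/a)$, $\Cb(y,z/b)$ and $\Cb(x,z/c)$ have rank $2$.
\end{itemize}
An interpretable field of rank $1$ gives rise to one. Take affine maps $a,b$ and a point $x$, of total rank $5$, and put $c=ba$, $y=ax$ and $z=cx$. Then replace each entry by an interalgebraic tuple from the home sort. The converse is due to Hrushovski.

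\begin{fact}[{\cite[Theorem~5.4.5]{pillay} and \cite[Theorem~3.27]{poizat}}]\label{fieldconf}
A strongly minimal structure over which there is a field configuration interprets an infinite field.
\end{fact}

\subsection{Choice of a curve}

\begin{lemma}\label{faithful}
There is a complete type $q(x,y,s)$, with $y,s\in M$ and $x$ imaginary, such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item each of $x,y,s$ has rank $1$, any two are independent, and the third is algebraic over them;
\item if $(x,y,s)$ and $(x',y,s)$ realize $q$ and $s\notin\acl(x,x')$, then $x=x'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t\in M^2$ of rank $1$ with $C_t$ infinite, and take $(y,s)\in C_t$ not algebraic over $t$. By Lemma~\ref{twopoint}, $t\in\acl(y,s)$, so $\rk(y,s)=2$. Let $x=\Cb(y,s/t)$, which we may take to be a single imaginary, and let $q=\tp(x,y,s)$. The element $x$ is interalgebraic with $t$, so (i) follows from (C1).

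In (ii), the type of $(y,s)$ over $x,x'$ is a common non-forking extension of its stationary types over $x$ and over $x'$. An automorphism of a monster model over $\Mm_0$ taking $(x,y,s)$ to $(x',y,s)$ therefore fixes their global non-forking extension. So it fixes the canonical base $x$.
\end{proof}

Fix a realization $(x,y,s)$ of $q$ with $\dim(y,s)=2$. Let $X,Y,Y'$ be the smooth projective models of the curves $\loc(x)$, $\loc(y)$, $\loc(s)$, and let $Q\subseteq X\times Y\times Y'$ be the locus of $(x,y,s)$. It is an irreducible surface, all of whose generic points realize $q$. Its projections to $X\times Y$ and to $X\times Y'$ are surjective, and they have fibres of positive dimension only over $k$-points.

Let $N$ be an $\Mm_0$-interpretable strongly minimal set containing $x$. It is in finite-to-finite correspondence with $M$. Give $N$ the structure induced over the finitely many parameters used to define it and the correspondence. Then $N$ satisfies the assumptions of Section~\ref{setting}, and ranks of tuples from $N$ are the same in $N$ as in $\Mm$. So the results of Section~\ref{spec} apply to $N$.

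Call a point of $X(K)$ \emph{constant} if it belongs to $X(k)$. The other points are generic, and we identify them with the corresponding elements of $N$. For $a\in X(K)^n$, let $\rk(a)$ be the rank of the tuple of its non-constant coordinates. Then $\dim(a)\le\rk(a)$, and we again call $a$ coherent if equality holds.

\begin{lemma}\label{base}
There are only finitely many $(c,c')\in X(k)\times Y(k)$ such that $\{(c,c')\}\times Y'\subseteq Q$.
\end{lemma}

\begin{proof}
Let $\Gamma\subseteq X\times Y$ be the locus of $(x,y)$ over the algebraic closure of $k(s)$, formed for each $i$. The separable degrees $n_1,n_2$ of its projections are finite, since $y\in\acl(x,s)$ and $x\in\acl(y,s)$. We fix $i$, drop it from the notation, and bound the number of pairs by $2n_1n_2$.

The components of the fibre of $Q$ over $s$ are conjugate over $k(s)$, so all the pairs in question are $k$-points of $\Gamma$. If the projections of $\Gamma$ have inseparable degrees $r_1,r_2$, replace $X$ and $Y$ by the curves with function fields $k(X)^{1/r_1}$ and $k(Y)^{1/r_2}$, and $\Gamma$ by its reduced preimage. This does not change the number of $k$-points, and the projections now have degrees $n_1,n_2$.

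As $\dim(x,y)=2$, the curve $\Gamma$ is not defined over $k$. Let $\Gamma'\ne\Gamma$ be a conjugate of it over $k$. It is algebraically equivalent to $\Gamma$ and contains the same $k$-points. Their number is therefore at most $\Gamma\cdot\Gamma'=\Gamma^2$. By the Castelnuovo--Severi inequality \cite[Exercise~V.1.9]{hart77}, $\Gamma^2\le2n_1n_2$.
\end{proof}

Let $B\subseteq X(k)$ be the finite set of first coordinates of these pairs.

\subsection{Coherent varieties}

\begin{defn}
An irreducible closed internal subvariety of $X^n$ is \emph{coherent} if its generic points are coherent.
\end{defn}

Points of $X(k)$ are coherent, and so is $X$. The class is closed under products, and under images by maps that omit, permute or repeat coordinates. It remains to understand intersections. In the next two proofs we discard the coordinates that are constant on $Z$. The generic points of $Z$ then lie in an $\Mm_0$-definable subset of a power of $N$, of rank $\dim Z$.

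\begin{lemma}\label{constants}
If $Z$ is coherent and $c\in X(k)$, then $Z\cap\{x_1=c\}$ is a finite union of coherent varieties.
\end{lemma}

\begin{proof}
We may assume that no coordinate is constant on $Z$. Put $m=\dim Z$. All fibres of $x_1\colon Z\to X$ have pure dimension $m-1$.

Let $b,b'$ be generic points of the same component of the fibre over $c$, with $\dim(b,b')=2m-2$. The fibre product $Z\times_XZ$ is locally cut out by one equation in $Z\times Z$, so it has pure dimension $2m-1$. Let $(a,a')$ be a generic point of a component of it containing $(b,b')$. As $\dim(a'/a)\le m-1$, the point $a$ is generic in $Z$, and likewise so is $a'$. These two tuples have rank $m$ and share a non-constant coordinate. So $\rk(a,a')\le2m-1$, and $(a,a')$ is coherent. Apply Corollary~\ref{matroid} to the coordinates at which $(b,b')$ is not constant. Together with Lemma~\ref{dimrk}(ii), it gives
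\[
2\rk(b)=\rk(b,b')\le2m-1.
\]
Hence $\rk(b)\le m-1$, and the component is coherent.

Each component dominates $X^I$ for some set $I$ of $m-1$ indices other than $1$. Fix $I$ and a generic $e\in X^I$. The fibre of $Z\to X\times X^I$ over $(c,e)$ has dimension $0$, and it contains a generic point of every component dominating $X^I$. By Fact~\ref{count} it is no larger than the fibre over a generic point of $X\times X^I$. The latter consists of generic points of $Z$. So it is contained in the fibre of a definable set of rank $m$ over a tuple of rank $m$, and is finite.
\end{proof}

\begin{lemma}\label{diagonals}
If $Z$ is coherent and $\Delta$ is the diagonal $x_1=x_2$, then $Z\cap\Delta$ is a finite union of coherent varieties.
\end{lemma}

\begin{proof}
By Lemma~\ref{constants} we may assume that no coordinate is constant on $Z$. We may also assume that $Z\not\subseteq\Delta$. Put $m=\dim Z$. The components of $Z\cap\Delta$ have dimension $m-1$.

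Let $a$ be generic in $Z$, and let $b$ be generic in one of these components. If some $b_j$ is constant, the component is also a component of $Z\cap\{x_j=b_j\}$, and so is coherent. Otherwise $(b_1,b_2)$ is a proper specialization of $(a_1,a_2)$, of dimension $1$. So $\rk(a_1,a_2)=2$, whereas $\rk(b_1,b_2)=1$. Corollary~\ref{matroid} gives $\rk(b)<m$, and again the component is coherent.

To count the components we deform the diagonal. Those on which $x_1$ is a constant from $B$ are finite in number, by Lemma~\ref{constants}. For each set $I$ of $m-1$ indices, we bound the number of the other components that dominate $X^I$. Let
\[
W=\{(x,y,s,s')\in Z\times Y\times Y'\times Y':\ x_1,x_2\notin B,\ (x_1,y,s)\in Q,\ (x_2,y,s')\in Q\},
\]
and let $\pi$ be the projection of $W$ to $V=X^I\times Y'\times Y'$. Since $Q$ is a divisor in a smooth threefold, the components of $W$ have dimension at least $m+1=\dim V$.

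Take $(e,s)$ generic in $X^I\times Y'$. Each component to be counted has a generic point $x$ with $x_I=e$. As $Q$ projects onto $X\times Y'$, this point extends to a point of $\pi^{-1}(e,s,s)$.

We claim that this fibre has dimension $0$. Let $(x,y,s,s)$ belong to it. Since $s$ is not constant, $\dim(y/x_1,s)=0$. If $\dim(x/e,s)>0$, then $\dim(x/s)\ge m$, so $x$ is generic in $Z$ and $\dim(s/x)=1$. But then $(x_1,y,s)$ and $(x_2,y,s)$ are generic in $Q$ and $x_1\ne x_2$, contradicting Lemma~\ref{faithful}(ii). This proves the claim.

By Fact~\ref{count}, it is now enough to show that the fibre over a generic $(e,s,s')\in V$ is finite. Let $(x,y,s,s')$ lie in it. As $x_1,x_2\notin B$, we have $\dim(s,s'/x,y)=0$, and so $\dim(x,y)=m+1$. Thus $x$ is generic in $Z$, and both $(x_1,y,s)$ and $(x_2,y,s')$ realize $q$. All such tuples lie in one $\Mm_0$-definable set of rank at most $m+1$. The fibre of that set over $(e,s,s')$, a tuple of rank $m+1$, is finite.
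\end{proof}

\begin{rem}
The passage from $M$ to $N$ cannot be skipped. In Example~\ref{cover}, the smooth projective model of the universe is a double cover of $E$ with infinitely many branch points. The graph of $\varepsilon$ is coherent, and it meets the diagonal above each of them.
\end{rem}

\subsection{Construction of a Zariski geometry}

Call a subset of $X(k)^n$ \emph{closed} if it is a finite union of sets $Z(k)$ with $Z$ coherent. Let $\Xx$ be the structure on $X(k)$ whose basic relations are the closed sets.

\begin{thm}\label{zariski}
$\Xx$ is a Zariski geometry, in which $Z(k)$ is irreducible of dimension $\dim Z$ for every coherent $Z$.
\end{thm}

\begin{proof}
Products of closed sets are closed. So are projections, because $X$ is projective. The intersection of two closed sets is obtained from their product by intersecting with diagonals and projecting, so it is closed by Lemma~\ref{diagonals}. Preimages under the maps in (Z0) are closed in the same way, using also Lemma~\ref{constants}.

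An internal variety is determined by its $k$-points, and an irreducible one is not a finite union of proper subvarieties. So the irreducible closed sets are the $Z(k)$. A proper inclusion between them lowers $\dim Z$, which is at most $n$. Hence the topologies are Noetherian. If $\dim Z>0$, then fixing a non-constant coordinate produces a coherent subvariety of codimension one. So the Krull dimension of $Z(k)$ is $\dim Z$.

We have verified (Z0) and (Z1). Axiom (Z3) holds because a diagonal is locally given by one equation. As for (Z2), each fibre of a closed set is closed in $X(k)$, so it is finite or equal to $X(k)$. If the finite fibres were unbounded in size, $\aleph_1$-saturation of the ultraproduct would give an infinite fibre different from $X(k)$.
\end{proof}

By \L o\'s's theorem, $X(K)$ with the relations $Z(K)$ is an elementary extension of $\Xx$. Ranks in the sense of $\Xx$ will be taken over $X(k)$.

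\begin{lemma}\label{transfer}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every type of $\Xx$ over $X(k)$ in finitely many variables is realized by a coherent tuple from $X(K)$.
\item A coherent tuple has the same rank in $\Xx$ as in $\Mm$.
\item If $(v,w)$ is coherent, then $\Cb(v/w)$ has the same rank in $\Xx$ as in $\Mm$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Fact~\ref{hzfact}, a type over $X(k)$ is determined by the smallest closed set in it. That set is irreducible, and its dimension is the rank of the type. If it is $Z(k)$, then a generic point of $Z$ realizes the type. This proves (i) and (ii).

For (iii), choose in each $K_i$ a field-theoretic Morley sequence of $v$ over the algebraic closure of $k(w)$, and let $v_1,v_2,\dots$ be the resulting sequence in $K$. For each $l$,
\[
\rk(w,v_1,\dots,v_l)\le\rk(w)+l\cdot\rk(v/w)=\dim(w)+l\cdot\dim(v/w)=\dim(w,v_1,\dots,v_l).
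\]
So $(w,v_1,\dots,v_l)$ is coherent, and the sequence is independent over $w$ in both structures. It is also indiscernible over $w$ in both, since types are determined by loci. It is therefore a Morley sequence in both, and (iii) follows from (ii) and~\eqref{cb}.
\end{proof}

\begin{prop}\label{existence}
$\Mm_0$ interprets an infinite field.
\end{prop}

\begin{proof}
We first show that $\Xx$ is not locally modular. Let $C$ now denote a family as in Fact~\ref{family} for the structure $N$. Take $z\in X(K)^2$ of dimension $2$, and $t\in C^z$ with $\dim(z,t)=3$. Extend $z$ to a field-theoretic Morley sequence $z,z_1,z_2,\dots$ over the algebraic closure of $k(t)$, formed in each $K_i$. Its terms belong to $X(K)^2\cap C_t$. As in the last proof, it is a Morley sequence over $t$ in $\Mm$, and its finite parts are coherent. By Lemma~\ref{twopoint}, $t$ is algebraic over $w=(z_1,z_2)$. So $\rk(z/w)=1$, and $\Cb(z/w)=\Cb(z/t)$ has rank $2$ by~\eqref{cb}. By Lemma~\ref{transfer} the same is true in $\Xx$.

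By Fact~\ref{hzfact}, $\Xx$ interprets a field of rank $1$, so there is a field configuration over $\Xx$. By Lemma~\ref{transfer}(i) we may take it to be a coherent tuple from $X(K)$, and we may delete its constant coordinates. The definition of a field configuration mentions only ranks of subtuples and of canonical bases. By Lemma~\ref{transfer}(ii) and (iii), the same tuple is a field configuration in $N$. Now apply Fact~\ref{fieldconf}.
\end{proof}

\subsection{Purity of the field and proof of the main theorem}

\begin{prop}\label{pure}
Let $F$ be an infinite field interpretable in $\Mm_0$. Then $F$ is strongly minimal and isomorphic to $k$, and every $\Mm_0$-definable subset of $F^n$ is definable in the field $F$.
\end{prop}

\begin{proof}
The field $F$ is an ultraproduct of fields definable in the $k_i$, and these are infinite by Lemma~\ref{dimrk}. An infinite field definable in an algebraically closed field is definably isomorphic to it \cite[Theorem~4.15]{poizat}. So we may identify $F$ with $k$, in such a way that definable subsets of $F^n$ are internal constructible sets. In particular $\rk F=\dim F=1$. An infinite field of finite Morley rank has Morley degree one, so $F$ is strongly minimal.

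It suffices to show that every definable function $h\colon k^n\to k$ is definable in the field $k$. Let first $n=1$. If $h$ has an infinite fibre, it is constant off a finite set. Otherwise its fibres have bounded size. Outside a set of dimension $0$ we can then write $h=\tau\circ g$. Here $g$ is an internal separable non-constant rational function, and $\tau$ is an ultraproduct of integer powers of Frobenius maps (the identity in those factors that have characteristic $0$). The degree of $g$ is the size of a general fibre of $h$. It is thus finite, and $g$ is an ordinary rational function over $k$.

Let $h_1(u)$ be the value of $h$ on $g^{-1}(u)$ if there is exactly one such value, and $0$ otherwise. The function $h_1$ is definable, and it agrees with $\tau$ outside a set of dimension $0$. For any $x\in k$, the set of $u$ satisfying
\[
h_1(x+u)-h_1(u)=\tau(x)
\]
is definable and of dimension $1$, hence cofinite. This characterizes $\tau(x)$, so $\tau$ is definable. Its fixed field is then finite or equal to $k$. So $\tau$ is the identity or an ordinary power of the Frobenius of $k$. Finally, the set on which $h=\tau\circ g$ is definable and of dimension $1$, hence cofinite. This settles the case $n=1$.

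Now let $h\colon k^n\times k\to k$ be definable. Each function $h(a,\cdot)$ is definable in the field $k$, and by saturation finitely many ring formulas suffice for all $a$. By elimination of imaginaries in $k$, there is a single ring formula $\varphi(x,y,w)$ such that, for each $a$, exactly one tuple $w=c(a)$ makes $\varphi$ define the graph of $h(a,\cdot)$. The map $c$ is definable in $\Mm_0$. By induction it is definable in the field, and therefore so is $h$.
\end{proof}

\begin{thm}\label{main}
Let $\Mm$ be a pseudo-constructible strongly minimal structure, in any language, that is not locally modular. Then $\Mm$ interprets an algebraically closed field $F$. The field is in definable finite-to-finite correspondence with the universe of $\Mm$, and every $\Mm$-definable subset of $F^n$ is definable in the field $F$.
\end{thm}

\begin{proof}
A family as in Fact~\ref{family}, in an elementary extension of $\Mm$, involves finitely many symbols. So the reduct of $\Mm$ to any large enough finite language is not locally modular. Enumerate the theory of such a reduct, and let $\Mm_i$ be a constructible model of its first $i$ sentences. We are then in the setting of Section~\ref{setting}, and $\Mm_0$ is elementarily equivalent to the reduct. By Proposition~\ref{existence}, $\Mm_0$ interprets an infinite field. Strongly minimal theories eliminate $\exists^\infty$ in all imaginary sorts. So the existence of parameters for which given formulas interpret an infinite field is a first-order statement, and $\Mm$ interprets an infinite field $F$.

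Let $D\subseteq F^n$ be $\Mm$-definable. Repeat the construction in a finite language with enough symbols and constants to define $F$ and $D$. By Proposition~\ref{pure}, the corresponding field in $\Mm_0$ is algebraically closed and strongly minimal, and the set corresponding to $D$ is defined by a ring formula with some parameters. These properties pass to $\Mm$. Lastly, any strongly minimal set interpretable in $\Mm$ is in definable finite-to-finite correspondence with the universe.
\end{proof}

\begin{cor}\label{acfa}
Let $\Mm$ be a strongly minimal structure interpretable in a model of \textup{ACFA}, of any characteristic. Then $\Mm$ is locally modular or interprets an algebraically closed field, on which it induces the pure field structure.
\end{cor}

\begin{proof}
By Example~\ref{frob}, $\Mm$ is pseudo-constructible.
\end{proof}

\begin{cor}
A pseudo-constructible structure of finite Morley rank is one-based or interprets an algebraically closed field.
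\end{cor}

\begin{proof}
If it is not one-based, it interprets a strongly minimal set that is not locally modular (see \cite[Chapter~2]{pillay}). Apply Theorem~\ref{main} to that set.
\end{proof}

\begin{rem}
The strongly minimal sets of \cite{hr93} are not locally modular and interpret no infinite group. By Theorem~\ref{main}, each of them satisfies a single sentence that has no model interpretable in any algebraically closed field.
\end{rem}

\end{document}
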